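\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem*{remarks}{Remarks}
\title{On the stability of the V-states for the generalized quasi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We classify the V-states close to the disc for the generalized SQG equations with $\alpha\in]0,2[$, and we find the sharp threshold for their stability. In a fixed H\"older neighborhood of the disc, every V-state lies on one of the $m$-fold branches, whatever its angular velocity. It is linearly stable when the deviation of its curvature from $1$ is below an explicit constant, and nonlinearly unstable in $L^1$ when the deviation is above it. For the SQG equation this constant is $(\log 2)^{-1/2}$. No symmetry is imposed on the perturbations.
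\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper deals with the stability of rigidly rotating vortices for the generalized surface quasi-geostrophic equation
\begin{equation}\label{E}
\partial_t\theta+v\cdot\nabla\theta=0,\qquad v=-\nabla^\perp\psi,\qquad \psi(z)=c_\alpha\int_{\RR^2}\frac{\theta(z')}{|z-z'|^\alpha}\,dz',
\end{equation}
where $\alpha\in]0,2[$ and $c_\alpha=\frac{\Gamma(\alpha/2)}{2^{2-\alpha}\pi\Gamma(1-\alpha/2)}$, so that $\psi=(-\Delta)^{-1+\frac\alpha2}\theta$. The value $\alpha=1$ gives the SQG equation, and the Euler equations correspond to $\alpha=0$. A patch is a solution $\theta(t)={\bf 1}_{D_t}$. Smooth patches exist locally in time \cite{R,G,CCCGW}. A \emph{V-state} is a patch that rotates at a constant angular velocity $\Omega$ without changing its shape.

For the Euler equations, the first non-circular examples were Kirchhoff's ellipses. Deem and Zabusky \cite{DZ} computed V-states with $m$-fold symmetry, and Burbea \cite{B} obtained them by bifurcation from the disc. For \eqref{E}, Hassainia and Hmidi \cite{HH} constructed a branch $V_m$ of $m$-fold V-states for every $m\ge2$ and $\alpha\in]0,1[$. Castro, C\'ordoba and G\'omez-Serrano treated $\alpha\in[1,2[$ and proved that the boundaries are analytic \cite{CCG,CCG2}. Later work concerns rigidity \cite{GPSY,P}, global branches and corners for the Euler equations \cite{HMW,HTZ}, and quasi-periodic patches \cite{HHM}. The monograph \cite{H} gives an account of the subject.

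Much less is known about stability. Love \cite{L} showed that Kirchhoff's ellipses lose linear stability at aspect ratio $3$, and nonlinear versions of this result are in \cite{T,GHS}. These works rely on the explicit form of the ellipse. Burbea's V-states were studied numerically in \cite{BL}. Their stability under $m$-fold perturbations, subject to a condition on the support, is proved in \cite{W,CJ}. They are expected to become unstable along the branch for $m\geq 3$, and this is recorded as an open problem in \cite{CGP}. For the Burgers--Hilbert model, small waves are spectrally stable \cite{CCZ}, and one unstable threefold wave was found with computer assistance \cite{CGP}. When $\alpha>0$ the ellipses do not rotate \cite{HH}, and we know of no earlier stability threshold for the branches $V_m$.

We answer two questions: what are the V-states near the disc, and which of them are stable? Both need estimates that are uniform in $m$, because every neighborhood of the disc meets all the branches. The stability criterion turns out to be geometric, and it does not involve $m$. Set
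\begin{equation}\label{kappa}
\kappa_\alpha\triangleq\Big(\frac{\alpha(\alpha^2-1)}{2^\alpha-2}\Big)^{\frac12}\quad(\alpha\ne1),\qquad \kappa_1\triangleq\frac1{\sqrt{\log2}},\qquad p\triangleq\max\Big(\frac32,\,2-\alpha\Big).
\end{equation}
Here is a short form of the result. The full statement is Theorem \ref{T2}.

\begin{theorem}\label{T1}
Let $\alpha\in]0,2[$ and $\eta>0$. There is $\delta>0$ with the following property. Let $D$ be a non-circular V-state of area $\pi$, centered at the origin, whose boundary is $\delta$-close to the unit circle in $C^p$. Let $\mathcal K$ be the curvature of $\partial D$.
\begin{enumerate}
\item Up to a rotation, $D$ belongs to one of the branches $V_m$, $m\ge2$.
\item If $\|\mathcal K-1\|_{L^\infty}\le\kappa_\alpha-\eta$, then $D$ is linearly stable.
\item If $\|\mathcal K-1\|_{L^\infty}\ge\kappa_\alpha+\eta$, then $D$ has an exponentially growing mode and is nonlinearly unstable in $L^1$, modulo rigid motions.
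\end{enumerate}
\end{theorem}

Since $p<2$, stable and unstable V-states both occur in every $C^p$ neighborhood of the disc.

Let us describe the mechanism. A V-state with boundary $r\simeq1+s\cos mx$ couples the frequencies $m+q$ and $m-q$ of a perturbation. These two modes carry energies of opposite signs. We reduce the spectral problem to a $2\times2$ matrix for each $q$. For large $m$, its determinant is asymptotically
$$
q^2\Big(q^2-\frac{m^4s^2}{\kappa_\alpha^2}\Big)-\zeta^2,
$$
where $\zeta$ is a rescaled time frequency. The roots first leave the real axis for $q=1$, at $m^2s\simeq\kappa_\alpha$, and $m^2s$ is the amplitude of the curvature.

This is a sideband instability of the type found by Benjamin and Feir \cite{BF} for water waves, and proved for them in \cite{BM,NS,BMV}. The closest precedent for \eqref{E} is the work of Hunter and Shu \cite{HS}, who derived a cubic model for nearly flat fronts and a formal Schr\"odinger approximation for its wave trains. We work with the full equation. The sideband parameter $q/m$ is now discrete, which creates the threshold, and stability requires control of the whole spectrum. Our main tool is a multilinear estimate for the energy in a norm adapted to the frequency $m$ (Proposition \ref{multi}). It covers the three regimes $\alpha<1$, $\alpha=1$ and $\alpha>1$ at once.

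\begin{remarks}
${\bf 1)}$ One has $\kappa_{1/2}\simeq0.80$ and $\kappa_1\simeq1.20$. Since $\mathcal K\simeq1+m^2s\cos mx$, convexity is lost at $m^2s\simeq1$. Thus for $\alpha=\frac12$ there are strictly convex unstable V-states arbitrarily close to the disc. For SQG all the convex ones near the disc are linearly stable.

\smallskip
${\bf 2)}$ We continue $V_m$ up to an amplitude of order $1/m$, while its stable part ends at amplitude $\kappa_\alpha/m^2$. For large $m$, all but a fraction $O(1/m)$ of this arc is unstable.

\smallskip
${\bf 3)}$ The instability is proved by constructing a patch that converges to the V-state as $t\to-\infty$. By reversibility we obtain regular patches that exist for all positive times, are not periodic, and converge exponentially to a V-state.

\smallskip
${\bf 4)}$ Below the threshold we prove linear stability only. Nonlinear stability for all times remains open; see Section \ref{last}.
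\end{remarks}

Sections 2 to 4 contain the notation, the boundary equation and some elementary tools. The full result is stated in Section 5. Section 6 gives the multilinear estimates, and Section 7 constructs the branches uniformly in $m$. The spectrum is studied in Section 8 and the nonlinear instability in Section 9. Section 10 proves the classification and Theorem \ref{T1}. Section 11 comments on the case $\alpha=0$.

\section{Notation}
\begin{enumerate}
\item[$\bullet$] We write $\kappa=\kappa_\alpha$. Unless stated otherwise, $C$ and the constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $\alpha$. We write $A\approx B$ when $A\lesssim B\lesssim A$.
\item[$\bullet$] On $\TT=\RR/2\pi\ZZ$ we set $e_k=e^{ikx}$, $\langle u,v\rangle=\frac1{2\pi}\int_\TT u\bar v\,dx$ and $u_k=\langle u,e_k\rangle$. Our function spaces consist of functions with zero mean, so that frequencies are non-zero.
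\item[$\bullet$] The matrix of an operator $R$ is $R_{kk'}=\langle Re_{k'},e_k\rangle$. We define $J$ by $Je_k=e_k/k$.
\item[$\bullet$] For $x,y\in\TT$ we put $\tau=x-y$, $\sigma=|2\sin(\tau/2)|$ and $[u]=u(x)-u(y)$.
\end{enumerate}

\section{Preliminaries on the V-states}
\subsection{Boundary equation}
We use the Hamiltonian form of contour dynamics, as in \cite{HHM}. A star-shaped domain of area $\pi$ is written
$$
D_h=\big\{re^{ix};\ r^2<1+2h(x)\big\},\qquad \int_\TT h\,dx=0.
$$
The distance to the circle in Theorem \ref{T1} is $\|h\|_{C^p}$. Let $Z=\sqrt{1+2h}\,e^{ix}$ be the boundary point. The normal velocity is the tangential derivative of $\psi$, so the patch equation is $\partial_th=\partial_x\big(\psi(Z)\big)$. Moreover, $\psi(Z)$ is the first variation of
$$
E(h)=\frac{c_\alpha}2\iint_{D_h\times D_h}\frac{dz\,dz'}{|z-z'|^\alpha}\cdot
$$
Put $H(h)=\frac1{2\pi}\big(E(0)-E(h)\big)$, and let $\nabla H$ be its gradient for $\langle\cdot,\cdot\rangle$ on functions with zero mean. The equation becomes
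\begin{equation}\label{CD}
\partial_th+\partial_x\nabla H(h)=0.
\end{equation}
The center of mass is conserved. Indeed, $\frac{d}{dt}\int_{D_h}z\,dz=-\int_{\partial D_h}\psi\,dZ$, which vanishes because $E$ is invariant under translations. A V-state is given by a solution of
\begin{equation}\label{V}
\nabla H(h)=\Omega h
\end{equation}
such that the center of mass of $D_h$ is the origin.

\subsection{Expansion of the energy}
Let $r_a=\sqrt{1+2a}$ and
$$
K(a,b,\tau)=c_\alpha\big(r_ar_b\sigma^2+(r_a-r_b)^2\big)^{-\frac\alpha2},\qquad
\Phi(a,b,\tau)=\int_{-1/2}^a\int_{-1/2}^bK(a',b',\tau)\,da'db'.
$$
Then $E(h)=\frac12\iint\Phi(h(x),h(y),\tau)\,dx\,dy$. As $K$ is symmetric in $(a,b)$, the combination $\Phi(a,a,\tau)+\Phi(b,b,\tau)-2\Phi(a,b,\tau)$ equals $\int_b^a\int_b^aK$. The diagonal terms give the energies of discs. Hence
\begin{equation}\label{exp}
E(h)=\frac{E(0)}{2\pi}\int_\TT(1+2h)^{2-\frac\alpha2}dx-\frac{c_\alpha}4\iint_{\TT^2}\frac{[h]^2}{\sigma^\alpha}\,\mathcal F\Big(h(x),h(y),\frac{[h]^2}{\sigma^2}\Big)dx\,dy,
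\end{equation}
where, with $r(\xi)=r_{\xi a+(1-\xi)b}$,
$$
\mathcal F(a,b,\chi)=\int_0^1\!\!\int_0^1\Big(r(\xi)r(\xi')+\frac{4(\xi-\xi')^2\chi}{(r(\xi)+r(\xi'))^2}\Big)^{-\frac\alpha2}d\xi\,d\xi'.
$$
This function is holomorphic near $0\in\CC^3$, and $\mathcal F(0,0,\chi)=1-\frac\alpha{12}\chi+O(\chi^2)$. Therefore, for $h$ small in the Lipschitz norm,
$$
H(h)=\sum_{n\ge2}H_n(h,\dots,h),
$$
with symmetric $n$-linear forms $H_n$.

By \eqref{exp}, the Hessian $\Lambda\triangleq\nabla^2H(0)$ is the Fourier multiplier $c_\alpha\int_\TT(1-\cos k\tau)\sigma^{-\alpha}d\tau$, plus a constant. Translated discs have the same energy, so the multiplier vanishes at $k=1$. Thus
\begin{equation}\label{Om}
\Lambda e_k=\Omega_ke_k,\qquad \Omega_k\triangleq c_\alpha\int_\TT\frac{\cos\tau-\cos k\tau}{\sigma^\alpha}\,d\tau.
\end{equation}
These are the bifurcation values found in \cite{HH,CCG}.

\subsection{Notions of stability}
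Let $W_k=1+\Omega_k$, and let $X^j$ be the space with norm
$$
\|u\|_j^2=\sum_kW_k\,(|k|W_k)^{2j}\,|u_k|^2.
$$
By Lemma \ref{basic} below, $W_k\ge1$, so that $X^j\subset H^j$ for $j\ge0$. The energy space $X=X^0$ is $L^2$ for $\alpha<1$ and $H^{\frac{\alpha-1}2}$ for $\alpha>1$. For $\alpha=1$ its weight is logarithmic.

In the rotating frame, the linearization of \eqref{CD} at a V-state $(h,\Omega)$ is
\begin{equation}\label{lin}
\partial_tu+\partial_xLu=0,\qquad L\triangleq\nabla^2H(h)-\Omega.
\end{equation}
Rotation invariance gives $Lh'=0$. A \emph{growing mode} is a non-zero solution $e^{\mu t}u(x)$ with $u\in X$ and $\operatorname{Re}\mu>0$.

\begin{definition}\label{defs}
The V-state is \emph{linearly stable} if there is a constant $C_h$ such that every smooth solution of \eqref{lin} satisfies
$$
\inf_{a\in\CC}\|u(t)-ah'\|_0\le C_h\|u(0)\|_0\qquad\text{for all }t.
$$
It is \emph{nonlinearly unstable} if there is $\beta>0$ such that, for every $N\ge3$, equation \eqref{CD} has a solution $\tilde h$ on $]-\infty,0]$ with
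$$
\sup_{t\le0}\,e^{-\beta t}\|\tilde h(t)-h(\cdot-\Omega t)\|_{H^N}<\infty,\qquad \inf_{\mathcal R}\big|D_{\tilde h(0)}\,\triangle\,\mathcal RD_h\big|>0.
$$
The infimum is over all rigid motions $\mathcal R$.
\end{definition}

In the second case, patches arbitrarily close to $D_h$ in $H^N$ move a fixed $L^1$ distance away from all the rigid copies of $D_h$, and they stay regular meanwhile.

\section{Tools}
\subsection{Basic integrals}
Set $\gamma\triangleq2c_\alpha\Gamma(2-\alpha)\sin(\pi\alpha/2)$. The first formula below is equivalent to the dispersion relation of \cite{HH,CCG}. The convexity of $k\Omega_k$ is also used in \cite{BCGS}.

\begin{lemma}\label{basic}
The following formulae hold, with equivalents as $k\to\infty$.
\begin{enumerate}
\item For $k\ge0$, \ $d_k\triangleq\Omega_{k+1}-\Omega_k=\gamma\,\dfrac{\Gamma(k+\frac\alpha2)}{\Gamma(k+2-\frac\alpha2)}\sim\gamma k^{\alpha-2}$.
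\item For $k\ge1$, \ $(k+1)\Omega_{k+1}-2k\Omega_k+(k-1)\Omega_{k-1}=\dfrac{\alpha k\,d_{k-1}}{k+1-\frac\alpha2}\sim\alpha\gamma k^{\alpha-2}$.
\item $\displaystyle c_\alpha\int_\RR\frac{\sin^4(\xi/2)}{|\xi|^{2+\alpha}}\,d\xi=\frac\gamma{4\kappa^2}\cdot$
\end{enumerate}
\end{lemma}

\begin{proof}
${\bf(1)}$ By \eqref{Om}, $d_k=c_\alpha\int_0^{2\pi}\sin\big((k+\frac12)\tau\big)\sigma^{1-\alpha}d\tau$. We apply the classical identity
$$
\int_0^\pi\sin^a\xi\;e^{ib\xi}d\xi=\frac{\pi e^{i\pi b/2}\,\Gamma(a+1)}{2^a\,\Gamma(1+\frac{a+b}2)\Gamma(1+\frac{a-b}2)},\qquad a>-1,
$$
with $a=1-\alpha$ and $b=2k+1$, and then the reflection formula.

${\bf(2)}$ The left side is $(k+1)d_k-(k-1)d_{k-1}$, and $d_k/d_{k-1}=(k-1+\frac\alpha2)/(k+1-\frac\alpha2)$.

${\bf(3)}$ We have $8\sin^4(\xi/2)=4(1-\cos\xi)-(1-\cos2\xi)$. For $0<\alpha<1$,
$$
\int_0^\infty\frac{1-\cos\xi}{\xi^{2+\alpha}}\,d\xi=\frac{\Gamma(2-\alpha)\sin(\pi\alpha/2)}{\alpha(1-\alpha^2)}\cdot
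$$
This gives the formula for $\alpha<1$. Both sides are analytic in $\alpha\in]0,2[$.
\end{proof}

\subsection{Weights adapted to a frequency}
For an integer $m\ge1$ we define
$$
w_k\triangleq m^{\alpha-1}+|\Omega_k-\Omega_m|,\qquad \|u\|_w^2\triangleq\sum_kw_k|u_k|^2,\qquad |f|_m\triangleq\|f'\|_{L^\infty}+m\|f\|_{L^\infty}.
$$
For $m=1$ one has $w_k=W_k$. For an operator $R$, we write $\|R\|_w$ for the supremum of $|\langle Ru,v\rangle|$ over $\|u\|_w=\|v\|_w=1$. Finally we set $\rho\triangleq W_m\,m^{-\alpha}$.

By Lemma \ref{basic}, $\Omega_k-\Omega_j\approx\int_j^k\xi^{\alpha-2}d\xi$ for $1\le j\le k$. Thus $\rho$ is comparable to $m^{-\alpha}$, $m^{-1}\log(2m)$ or $m^{-1}$, according as $\alpha<1$, $\alpha=1$ or $\alpha>1$. In particular $\rho\to0$ as $m\to\infty$. The same comparison yields
\begin{align}
|\Omega_k-\Omega_m|&\gtrsim w_k&&\text{if }|k|\le m/2\text{ or }|k|\ge3m/2,\label{w1}\\
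|\Omega_k-\Omega_m|&\gtrsim w_k/m&&\text{if }|k|\ne m,\label{w2}\\
w_{k'}/|k'|&\lesssim w_k/|k|&&\text{if }|k'|\ge|k|\ge m.\label{w3}
\end{align}
Splitting the integrals at $|\tau|=1/|k|$ and $|\tau|=1/m$, we also find
\begin{equation}\label{w4}
\int_\TT\frac{\min(1,|k|\sigma)^2}{\sigma^\alpha}\,d\tau\lesssim W_k\lesssim\rho m\,w_k,\qquad
\int_\TT\frac{\min(1,|k|\sigma)^2}{\sigma^\alpha\max(1,m\sigma)^2}\,d\tau\lesssim w_k.
\end{equation}

\subsection{Schur complements}\label{schur}
Let $F$ be a bounded sesquilinear form on a Hilbert space $\mathcal H_1\oplus\mathcal H_2$, with $\dim\mathcal H_1<\infty$. Suppose that the block $F_{22}$ is invertible, and let $S=F_{11}-F_{12}F_{22}^{-1}F_{21}$. Gaussian elimination shows that $F$ is invertible if $\det S\ne0$, and has a non-trivial kernel otherwise. If $F$ is Hermitian, its number of negative directions is the sum of those of $S$ and $F_{22}$.

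We shall also use the following fact. Let $F$ be Hermitian and invertible, with exactly one negative direction, and let $F(\varphi,\varphi)<0$. Then $F$ is coercive on the $F$-orthogonal complement of $\varphi$, because it is non-negative and invertible there. Signature arguments of this kind are classical for Hamiltonian systems; see \cite{LZ}.

\section{General statement}
\begin{theorem}\label{T2}
Let $\alpha\in]0,2[$. There exist $\delta_0,\delta_1>0$ and numbers $s_m\in]0,\infty]$, $m\ge2$, with
$$
\lim_{m\to\infty}m^2s_m=\kappa_\alpha,
$$
such that the following assertions hold.
\begin{enumerate}
\item For every $m\ge2$ there is an analytic curve $V_m$ of V-states $(h_{m,s},\Omega_{m,s})$, $|s|\le\delta_0/m$, with $\Omega_{m,0}=\Omega_m$. The function $h_{m,s}$ is real analytic and has the form
$$
h_{m,s}(x)=s\cos mx+\sum_{j\ge2}a_j(m,s)\cos jmx .
$$
\item Every V-state with $0<\|h\|_{C^p}\le\delta_1$ is a rotation of some $h_{m,s}$, with $0<s\le\delta_0/m$ and $s\lesssim\|h\|_{C^p}\,m^{-p}$.
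\item If $0<s\le\delta_0/m$ and $s<s_m$, then $h_{m,s}$ is linearly stable.
\item If $s_m<s\le\delta_0/m$, then $h_{m,s}$ has a growing mode and is nonlinearly unstable.
\end{enumerate}
\end{theorem}

For fixed $m$ and small $s$, these are the V-states of \cite{HH,CCG}, dilated so as to have area $\pi$.

\smallskip
{\bf$\bullet$ Outline of the proof.} We first show that, at frequency $m$, the cubic part of $H$ carries the small factor $\rho$ and the quartic part has an explicit leading term. This gives (1) in Proposition \ref{branch}. The numbers $s_m$ and the growing modes are found in Proposition \ref{thresh}. Assertion (3) is Proposition \ref{stable}, the rest of (4) is Proposition \ref{nonlin}, and (2) is Proposition \ref{class}.

\section{Regularity of the functional $H$}
\subsection{Estimates uniform in $m$}
We single out the quartic term of \eqref{exp} with the most singular kernel,
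$$
H_4^\flat(f_1,\dots,f_4)\triangleq-\frac{\alpha c_\alpha}{96\pi}\iint_{\TT^2}\frac{[f_1][f_2][f_3][f_4]}{\sigma^{2+\alpha}}\,dx\,dy.
$$

\begin{proposition}\label{multi}
Let $m\ge1$. Set $\vartheta_3=\rho$, and $\vartheta_n=1$ for $n\ge4$. For $n\ge3$ and complex-valued functions,
\begin{equation}\label{ml}
|H_n(u,v,f_3,\dots,f_n)|\le C^n\vartheta_n\|u\|_w\|v\|_w\prod_{j=3}^n|f_j|_m.
\end{equation}
The form $H_4-H_4^\flat$ satisfies the same bound with $\rho$ in place of $\vartheta_4$.
\end{proposition}

\begin{proof}
By \eqref{exp}, $H_n$ is a linear combination of the polarizations of $\int h^n$ and of
$$
\iint h(x)^i\,h(y)^j\,[h]^{2l+2}\,\sigma^{-\alpha-2l}\,dx\,dy,\qquad i+j+2l+2=n.
$$
The sum of the moduli of the coefficients is at most $C^n$. Normalize $|f_j|_m=1$, so that
$$
|f_j|\le m^{-1},\qquad |[f_j]|\le2m^{-1}\min(1,m\sigma).
$$
Since $\|u\|_{L^2}^2\lesssim m^{1-\alpha}\|u\|_w^2$, the local term is at most $Cm^{-\alpha}\|u\|_w\|v\|_w$, and $m^{-\alpha}\le\rho$.

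In a double integral, put $U=|[u]|$ if $u$ occupies a bracket. Otherwise let $U$ be $|u(x)|$ or $|u(y)|$, as appropriate, multiplied by $\min(1,m\sigma)$. Define $V$ from $v$ in the same way. Each bracket occupied by some $f_j$ provides a factor $\min(1,m\sigma)$. Once $U$ and $V$ are formed, exactly $2l$ of these factors remain. The integrand is therefore bounded by
$$
2^n\,m^{-(i+j)}\,\frac{UV}{\sigma^\alpha\max(1,m\sigma)^{2l}}\cdot
$$
We apply the Cauchy--Schwarz inequality, Parseval's identity and \eqref{w4}. When $u$ is not in a bracket, \eqref{w4} is used with $k=m$. If $l\ge1$, the integral is at most $C2^n\|u\|_w\|v\|_w$. If $l=0$, then $i+j\ge1$, and the integral is at most $C2^n\rho\|u\|_w\|v\|_w$.

Finally, no term with $l\ge1$ occurs for $n=3$, and the only one for $n=4$ is $H_4^\flat$.
\end{proof}

Summing the series, we get for small $|h|_m$
\begin{equation}\label{hess}
\|\nabla^2H(h)-\Lambda\|_w\lesssim\rho|h|_m+|h|_m^2.
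\end{equation}
Let $M_n(k_1,\dots,k_n)=H_n(e_{k_1},\dots,e_{k_n})$, which vanishes unless $\sum k_j=0$. By \eqref{ml},
\begin{equation}\label{symb}
|M_n(k_1,\dots,k_n)|\le C^n\vartheta_n\sqrt{w_{k_1}w_{k_2}}\;|k_3|\cdots|k_n|\qquad\text{if }|k_3|,\dots,|k_n|\ge m.
\end{equation}
When $\sum k_j=0$, the symbol of $H_4^\flat$ is $-\frac{\alpha c_\alpha}3\int_{-\pi}^\pi\prod_j\sin(k_j\tau/2)\,\sigma^{-2-\alpha}d\tau$. We substitute $\tau=\xi/m$ and use dominated convergence and Lemma \ref{basic}-(3). Together with the bound on $H_4-H_4^\flat$, this gives
\begin{equation}\label{M4}
\frac{M_4(k_1,\dots,k_4)}{m^{1+\alpha}}\longrightarrow-\frac{\alpha\gamma}{12\kappa^2}\qquad\text{as }m\to\infty,\quad\frac{(k_1,\dots,k_4)}m\to(1,1,-1,-1).
\end{equation}

We write $\nabla H(h)=\Lambda h+\mathcal N(h)$ and $\mathcal N(h)=\sum_{n\ge3}\mathcal N_n(h,\dots,h)$, where
\begin{equation}\label{Nn}
\mathcal N_n(f^2,\dots,f^n)_k=n\sum_{k_2+\dots+k_n=k}M_n(-k,k_2,\dots,k_n)\,f^2_{k_2}\cdots f^n_{k_n}.
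\end{equation}

\subsection{Sobolev estimates}
Put $\|f\|_A=\sum|k||f_k|$. Note that $\|f\|_A\lesssim\|f\|_2$ and $\sum|f_k|\lesssim\|f\|_1$.

\begin{proposition}\label{sob}
There is $\eps_0>0$ such that, for every $N\ge3$, the map $\partial_x\nabla H$ is analytic from $\{h\in X^N;\ \|h\|_A<\eps_0\}$ to $X^{N-1}$, and is bounded on bounded sets. Moreover, for $0\le j\le N-1$,
\begin{gather*}
\|\partial_x\nabla^2H(h)u\|_j\lesssim\|u\|_{j+1},\qquad
\|\partial_x\nabla^3H(h)(f,u)\|_j\lesssim\|f\|_{\max(j+1,2)}\|u\|_{j+1},\\
|\langle\nabla^3H(h)(f,u),v\rangle|\lesssim\|f\|_2\|u\|_0\|v\|_0,
\end{gather*}
with constants depending on $N$ and on a bound for $\|h\|_N$.
\end{proposition}

\begin{proof}
We take $m=1$ in the preceding estimates. The last bound follows from \eqref{ml}.

For the others, consider the part of \eqref{Nn} where $|k_2|$ is the largest input frequency. Then $|k|\le n|k_2|$, and \eqref{w3} gives $|k|W_k\lesssim n^2|k_2|W_{k_2}$. By \eqref{symb} and Young's inequality, the derivative of this part has $X^j$ norm at most
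$$
C_j\,n^{2j+2}\,C^n\,\|f^2\|_{j+1}\prod_{i\ge3}\|f^i\|_A.
$$
We sum over the position of the largest frequency and over $n$. The series converges for a value of $\eps_0$ independent of $N$.

This gives all the claims, except when $j=0$ and $u$ does not carry the largest frequency. In that case we bound the factor $|k_i|$ belonging to $u$ by $|k_2|$. This replaces $\|f^2\|_1\|u\|_A$ by $\|f^2\|_2\sum|u_k|$, which suffices.
\end{proof}

\section{Uniform bifurcation}
From now on $\eps\triangleq m|s|$, and
$$
b\triangleq-\frac{\alpha\gamma}{4\kappa^2}\,m^{1+\alpha}s^2,\qquad \tn f\triangleq\sum_k|k|e^{|k|/m}|f_k|.
$$
In statements involving an integer $q\ge1$, the symbol $o(\cdot)$ refers to the limit $\eps+q/m\to0$, uniformly in the other parameters. In this limit $m\to\infty$ and $\rho\to0$.

\begin{proposition}\label{branch}
There is $\eps_1>0$ such that, for $m\ge2$ and complex $s$ with $\eps\le\eps_1$, equation \eqref{V} has an even, $\frac{2\pi}m$-periodic solution $h_{m,s}=s\cos mx+g$, $\Omega=\Omega_{m,s}$, with $g_{\pm m}=0$. It is holomorphic in $s$ and real for real $s$. Writing $L=\Lambda-\Omega_m+R$, we have:
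\begin{enumerate}
\item $\tn g\lesssim\eps^2(\rho+\eps)$ and $|\Omega_{m,s}-\Omega_m|\lesssim m^{\alpha-1}\eps^2$.
\item $|R_{kk'}|\le r_{k-k'}\sqrt{w_kw_{k'}}$, where $(r_j)$ is supported in $m\ZZ$ and $\sum_{j\in\ZZ}r_je^{|j|/m}\lesssim\eps(\rho+\eps)$.
\item If $1\le q\le m/2$ and $k,k'\in\{q+m,q-m\}$, then
$$
R_{kk'}=O(m^{\alpha-1}\eps^2)\qquad\text{and}\qquad R_{kk'}=b+o(m^{\alpha-1}\eps^2).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
${\bf(1)}$ Let $f^2,\dots,f^n$ be $\frac{2\pi}m$-periodic. If $|k_2|$ is the largest input frequency in \eqref{Nn}, then $|k|\sqrt{w_{k_2}/w_k}\lesssim n|k_2|$ by \eqref{w3}. Thus \eqref{symb} gives
\begin{equation}\label{alg}
\tn{w^{-1}\mathcal N_n(f^2,\dots,f^n)}\le C^n\vartheta_n\prod_i\tn{f^i},
\end{equation}
where $w^{-1}$ is the multiplier $1/w_k$.

We look for $h=s(\cos mx+G)$, with $G$ even and with frequencies $jm$, $|j|\ge2$. Equation \eqref{V} reads
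$$
G_k=-\frac{\mathcal N(h)_k}{s(\Omega_k-\Omega)}\quad(|k|\ge2m),\qquad \Omega-\Omega_m=\frac2s\,\mathcal N(h)_m.
$$
Measure the unknowns by the norm $m^{-1}\tn G+m^{1-\alpha}|\Omega-\Omega_m|$. On a ball of small fixed radius, \eqref{w1} gives $|\Omega_k-\Omega|\gtrsim w_k$. By \eqref{alg}, the right-hand sides define a holomorphic map of size $O(\eps(\rho+\eps))$ on this ball. By Cauchy's estimates it is a contraction of the half ball when $\eps_1$ is small. This gives the solution and the bound on $g=sG$.

The function $\mathcal N_3(\cos mx,\cos mx)$ has no frequency $m$. Using \eqref{alg} again, we obtain
\begin{equation}\label{shift}
\Omega_{m,s}-\Omega_m=3s^2M_4(m,m,-m,-m)+O\big(m^{\alpha-1}\eps^2(\rho+\eps)\big),
\end{equation}
and $|M_4(m,m,-m,-m)|\lesssim m^{1+\alpha}$ by \eqref{symb}.

${\bf(2)}$ We have $R=\nabla^2H(h)-\Lambda-(\Omega_{m,s}-\Omega_m)$ and
\begin{equation}\label{entries}
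\big(\nabla^2H(h)-\Lambda\big)_{kk'}=\sum_{n\ge3}n(n-1)\sum_{k_3+\dots+k_n=k-k'}M_n(-k,k',k_3,\dots,k_n)\,h_{k_3}\cdots h_{k_n}.
\end{equation}
The claim follows from \eqref{symb} and (1).

${\bf(3)}$ Here $k-k'\in\{0,\pm2m\}$ and $w_k\approx w_{k'}\approx m^{\alpha-1}$. The term $n=3$ of \eqref{entries} therefore involves only $g$. Up to an error $O(m^{\alpha-1}\eps^2(\rho+\eps))$, we may keep only the term $n=4$, with $h$ replaced by $s\cos mx$. It equals
$$
6s^2M_4(-k,k,m,-m)\quad\text{if }k=k',\qquad 3s^2M_4(-k,k',\pm m,\pm m)\quad\text{if }k-k'=\pm2m.
$$
These quantities are $O(m^{\alpha-1}\eps^2)$. By \eqref{M4}, they are $2b(1+o(1))$ and $b(1+o(1))$ respectively. On the diagonal we subtract \eqref{shift}, which is $b(1+o(1))$.
\end{proof}

For real $s$, the $m$-fold symmetry places the center of mass at the origin. This proves Theorem \ref{T2}-(1). We take $\delta_0\le\eps_1/2$ and shall reduce it a finite number of times.

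We also need an ellipticity statement, in which the constants may depend on $m$ and $j$. Let $\Pi_K$ be the projection on the frequencies $|k|\le K$.

\begin{lemma}\label{ell}
Let $h=h_{m,s}$ with $0<s\le\delta_0/m$, and let $j\ge0$.
\begin{enumerate}
\item On the range of $\Pi_K$, the operator $\Pi_K\partial_x(\nabla^2H(h)+1)$ is an isomorphism from $X^{j+1}$ to $X^j$, with bounds independent of $K$.
\item For $\mu\in\CC$, the operator $\mu+\partial_xL:X^{j+1}\to X^j$ is Fredholm of index zero. If $u\in X$ and $(\mu+\partial_xL)u$ is smooth, then $u$ is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be obtained from $L$ by replacing $\Omega_k-\Omega_m$ with $w_k$ for $|k|<2m$. By \eqref{w1}, the matrix $w^{-1/2}Tw^{-1/2}$ is the sum of a diagonal matrix with entries $\approx1$ and a matrix dominated by $r_{k-k'}$. By Proposition \ref{branch}-(2) and a Neumann series, it is invertible for the norm $\|(a_ku_k)\|_{\ell^2}$, for any weight satisfying $a_k/a_{k'}\le e^{|k-k'|/m}$.

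The weight $(|k|W_k)^j$ is equivalent to such a weight: it suffices to make it constant on a large interval. Since $w_k$ and $W_k$ are comparable for fixed $m$, the operator $\partial_xT:X^j\to X^{j-1}$ is an isomorphism for every $j\ge0$. Now $L-T$ has finite rank and smooth range, and the embedding $X^{j+1}\subset X^j$ is compact. This gives the Fredholm property, and the smoothness follows by induction on $j$.

For (1), we estimate \eqref{entries} by the case $m=1$ of \eqref{symb}. It shows that $W^{-1/2}(\nabla^2H(h)+1)W^{-1/2}$ is the identity plus a matrix dominated by $\hat r_{k-k'}$, with $\sum\hat r_ie^{|i|/m}\lesssim\eps$. The same argument applies, and it is not affected by truncation.
\end{proof}

\section{Spectral study}
Let $X_q$ be the subspace of $X$ of complex functions with frequencies in $q+m\ZZ$. Equation \eqref{lin} preserves each $X_q$. Complex conjugation exchanges $X_q$ and $X_{m-q}$, so it is enough to consider $0\le q\le m/2$.

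A function $e^{-i\nu t}u$ solves \eqref{lin} if and only if $F(\nu)u=0$, where
$$
F(\nu)\triangleq L-\nu J=\operatorname{diag}\Big(\frac{\lambda_k-\nu}k\Big)+R,\qquad \lambda_k\triangleq k(\Omega_k-\Omega_m).
$$
For real $s$, the operator $L$ is symmetric. Consequently $\langle Lu,v\rangle$ and $\langle Ju,v\rangle$ are constant in time for any two smooth solutions $u,v$ of \eqref{lin}.

\subsection{Reduction to two modes}
The sequence $\lambda_k$ is odd in $k$. It is negative for $0<k<m$, and positive and increasing for $k>m$. For $1\le q<m$ we define
$$
\nu_q\triangleq\frac{\lambda_{m+q}-\lambda_{m-q}}2,\qquad \Delta_q\triangleq\frac{\lambda_{m+q}+\lambda_{m-q}}2,\qquad \omega\triangleq\frac{\alpha\gamma}2\,m^{\alpha-2}.
$$
As $\lambda_m=0$, we have $2\Delta_q=\sum_{|j|<q}(q-|j|)(\lambda_{m+j+1}-2\lambda_{m+j}+\lambda_{m+j-1})$. Lemma \ref{basic} then gives
\begin{equation}\label{gap}
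\Delta_q\gtrsim\omega q^2,\qquad \Delta_q=\omega q^2(1+o(1)).
\end{equation}
In particular $\nu_q<\lambda_{m+q}$. For $q\le m/2$ we also have $\nu_q\approx qm^{\alpha-1}$.

\begin{lemma}\label{red}
There is $c_0>0$ such that the following holds for $1\le q\le m/2$, complex $s$ with $\eps\le c_0$, and $|z|\le c_0qm^{\alpha-1}$. We have $\operatorname{Re}(\nu_q+z)>0$. In $X_q$, the block of $F(\nu_q+z)$ on the frequencies other than $q\pm m$ is invertible. For real $s$ and $z$, this block has exactly one negative direction.

Let $S$ be the corresponding Schur complement multiplied by $m/\omega$, and set
$$
\zeta=z/\omega,\qquad Y=m^4s^2/\kappa^2.
$$
Then $S$ is holomorphic in $(s,\zeta)$, and
\begin{equation}\label{S}
S=\begin{pmatrix}q^2-\zeta-\frac Y2&-\frac Y2\\[2pt]-\frac Y2&q^2+\zeta-\frac Y2\end{pmatrix}+o\big(q^2+|\zeta|+|Y|\big).
\end{equation}
Moreover, there is $K_0\ge1$ such that $S$ is positive definite when $s$ is real, $\zeta=0$ and $q^2\ge K_0Y$.
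\end{lemma}

\begin{proof}
Let $\nu=\nu_q+z$, whose real part is positive for small $c_0$. We examine the diagonal entries $f_k=\Omega_k-\Omega_m-\nu/k$ with the help of \eqref{w1}.
\begin{enumerate}
\item[$\bullet$] For $k=q$, we have $-\operatorname{Re}f_q\ge\Omega_m-\Omega_q\gtrsim w_q$.
\item[$\bullet$] For $k\le q-2m$, we have $\operatorname{Re}f_k\ge\Omega_k-\Omega_m\gtrsim w_k$.
\item[$\bullet$] For $k\ge q+2m$, we have $\nu_q/k<\lambda_{m+q}/k\le\frac35(\Omega_k-\Omega_m)$. Hence $\operatorname{Re}f_k\gtrsim w_k$ for small $c_0$.
\end{enumerate}
Since $\|R\|_w\lesssim\eps(\rho+\eps)$, the block is invertible, uniformly in the norm $\|\cdot\|_w$. In the real case it has the signature of its diagonal part.

The term $F_{12}F_{22}^{-1}F_{21}$ is $O(m^{\alpha-1}\eps^2(\rho+\eps)^2)$. By Proposition \ref{branch}-(3), the Schur complement is therefore
$$
\operatorname{diag}\Big(\frac{\Delta_q-z}{m+q},\ \frac{\Delta_q+z}{m-q}\Big)+\mathcal E,
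$$
where each entry of $\mathcal E$ is $O(m^{\alpha-1}\eps^2)$ and equals $b+o(m^{\alpha-1}\eps^2)$. Now $mb/\omega=-Y/2$ and $m^\alpha\eps^2/\omega\approx|Y|$. The last two claims follow from \eqref{gap}.
\end{proof}

\subsection{The threshold}
The leading matrix in \eqref{S} has determinant $q^2(q^2-Y)-\zeta^2$. At $\zeta=0$ its eigenvalues are $q^2$ and $q^2-Y$.

\begin{proposition}\label{thresh}
There are numbers $s_m\in]0,\infty]$, with $m^2s_m\ge\kappa/2$ and $m^2s_m\to\kappa$, such that the following holds for $0<s\le\delta_0/m$.
\begin{enumerate}
\item If $s<s_m$, then $Y\le\frac32$, and for each $1\le q\le m/2$ there is $\nu>0$ such that $F(\nu)$ is invertible on $X_q$ with exactly one negative direction.
\item If $s>s_m$, there is a growing mode.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{red} and Section \ref{schur}, for (1) it suffices to find a real $\zeta$ with $S>0$. For (2) it suffices to find a zero of $\det S$ with $\operatorname{Im}\zeta>0$. Non-real zeros come in conjugate pairs, because $\det S$ is real for real $s$ and $\zeta$.

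\emph{The case $Y\le\frac32$ and $m\ge m_0$, with $m_0$ large.} If $q^2\ge2K_0$, then $S>0$ at $\zeta=0$. For the finitely many other values of $q$, the error in \eqref{S} tends to zero as $m\to\infty$, since $\eps=\kappa\sqrt{|Y|}/m$. Thus $S>0$ at $\zeta=0$ whenever $q\ge2$, and also when $q=1$ and $Y\le\frac12$.

It remains to consider $q=1$ and $\frac12\le Y\le\frac32$. With $s=\kappa\sqrt Y/m^2$, the function $f_m(\zeta,Y)=\det S$ is holomorphic for $|\zeta|<3$, $|Y-1|<\frac34$. It converges uniformly to $1-Y-\zeta^2$. For $m\ge m_0$, Cauchy's estimates give $\partial_Yf_m<0$ on $[-2,2]\times[\frac12,\frac32]$. The function
$$
Y\longmapsto\max_{\zeta\in[-2,2]}f_m(\zeta,Y)
$$
is then continuous and strictly decreasing. It has a unique zero $Y_m\in]\frac12,\frac32[$, and $Y_m\to1$. We set
$$
s_m\triangleq\kappa\sqrt{Y_m}/m^2.
$$
If $Y<Y_m$, then $\det S>0$ at some real $\zeta$. The trace $2-Y+o(1)$ is positive, so $S>0$ there. If $Y>Y_m$, then $f_m(\cdot,Y)$ has no zero in $[-2,2]$. By Rouch\'e's theorem it has two zeros in $|\zeta|<2$, and these are not real.

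\emph{The case $m<m_0$.} We set $s_m=\infty$. As $Y\le m_0^2\delta_0^2/\kappa^2$, we can choose $\delta_0$ so that $Y\le1/K_0$. Then $S>0$ at $\zeta=0$ for all $q$.

\emph{The case $Y\ge\frac32$.} We take $q=\max(1,\lfloor\sqrt Y/2\rfloor)$, so that $a\triangleq q^2/Y$ lies in $[\frac1{16},\frac23]$. Then $\eps+q/m\lesssim\delta_0$. For small $\delta_0$, Lemma \ref{red} applies on the disc $|\zeta|\le Y$, and on this disc
$$
Y^{-2}\det S=-a(1-a)-(\zeta/Y)^2+o(1).
$$
By Rouch\'e's theorem there is a zero with $\zeta/Y$ close to $i\sqrt{a(1-a)}$.
\end{proof}

\subsection{Linear stability}
\begin{proposition}\label{stable}
Let $0<s\le\delta_0/m$. The stability estimate of Definition \ref{defs} holds for solutions in $X_0$. If $s<s_m$, it holds for all solutions.
\end{proposition}

\begin{proof}
\emph{The space $X_0$.} Write $h=h_{m,s}$. Differentiating \eqref{V} in $s$ gives $L\partial_sh=(\partial_s\Omega_{m,s})h$. Thus
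$$
h'\qquad\text{and}\qquad\partial_sh-t\,(\partial_s\Omega_{m,s})\,h'
$$
solve \eqref{lin}, and they are bounded modulo $h'$. By the conservation of $\langle J\cdot,\cdot\rangle$, the space
$$
\mathcal Z=\big\{u\in X_0;\ \langle Ju,h'\rangle=\langle Ju,\partial_sh\rangle=0\big\}
$$
is invariant. Proposition \ref{branch} and Cauchy's estimates give
$$
\|g/s\|_{L^2}+\|g'/(ms)\|_{L^2}+\|\partial_sg\|_{L^2}\lesssim\eps.
$$
For $u\in\mathcal Z$, the two constraints then imply $|u_m+u_{-m}|+|u_m-u_{-m}|\lesssim\eps\|u\|_{L^2}$. No non-zero combination of $h'$ and $\partial_sh$ has this property, so that $X_0=\operatorname{span}(h',\partial_sh)\oplus\mathcal Z$. By \eqref{w1}, for $u\in\mathcal Z$,
$$
\langle Lu,u\rangle\ge\sum_{|k|\ge2m}(\Omega_k-\Omega_m)|u_k|^2-C\eps\|u\|_w^2\gtrsim\|u\|_w^2.
$$
The left side is conserved, which proves the estimate in $X_0$.

\emph{The spaces $X_q$, $1\le q\le m/2$.} We first construct an eigenfunction of negative energy close to $e_q$. On $X_q$ we use the norm $|u|_*^2=\sum|\Omega_k-\Omega_m||u_k|^2$. By \eqref{w2}, the norm $\varrho$ of the form $R$ with respect to $|\cdot|_*$ satisfies
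$$
\varrho\lesssim m\eps(\rho+\eps)\le\min(2\kappa,m\delta_0)\,(\rho+\delta_0).
$$
Here we used $Y\le\frac32$. Since $\rho\to0$ as $m\to\infty$, the right side tends to zero with $\delta_0$, uniformly in $m$.

In $q+m\ZZ$, the number $\lambda_k$ is negative only for $k=q$ and for $k\le q-2m$. We have $|\lambda_q|\lesssim\int_q^m\xi^{\alpha-1}d\xi\lesssim m^\alpha$, while $\Delta_{m-q}\gtrsim m^\alpha$ by \eqref{gap}. Hence there is $c_1\in]0,1[$, depending only on $\alpha$, such that
$$
|\lambda_k|\ge\lambda_{2m-q}=|\lambda_q|+2\Delta_{m-q}\ge(1+2c_1)|\lambda_q|\qquad\text{for }k\le q-2m.
$$
For real $\nu'$ with $|\nu'-\lambda_q|\le c_1|\lambda_q|$, it follows that $|\lambda_k-\nu'|\gtrsim|\lambda_k|$ for all $k\ne q$ in $q+m\ZZ$. The block of $F(\nu')$ on these frequencies is thus uniformly invertible for $|\cdot|_*$. Its Schur complement is the real continuous function
$$
\nu'\longmapsto\frac{\lambda_q-\nu'+O(\varrho|\lambda_q|)}q,
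$$
which changes sign on the interval. We obtain $\nu'<0$ and $\varphi\in X_q$ with
$$
F(\nu')\varphi=0,\qquad|\varphi-e_q|_*\lesssim\varrho\,|e_q|_*.
$$
In particular $\langle L\varphi,\varphi\rangle=-(1+O(\varrho))|e_q|_*^2<0$. By Lemma \ref{ell}, $\varphi$ is smooth.

Now let $\nu>0$ be given by Proposition \ref{thresh}-(1). Then
$$
\langle F(\nu)\varphi,\varphi\rangle=(1-\nu/\nu')\langle L\varphi,\varphi\rangle<0.
$$
By Section \ref{schur}, the conserved form $F(\nu)$ is coercive on the $F(\nu)$-orthogonal complement of $\varphi$. Every solution in $X_q$ is the sum of a multiple of $e^{-i\nu't}\varphi$ and a solution that stays in this complement. Both parts are bounded in $X$ by a constant times $\|u(0)\|_0$.
\end{proof}

\section{Nonlinear instability}
Equation \eqref{CD} is quasilinear, and its order exceeds one when $\alpha>1$. We follow Grenier's idea \cite{Gr} of combining an approximate solution of high order with a rough energy estimate. The estimate avoids loss of derivatives by using powers of the linearized operator in place of space derivatives. General theorems on unstable manifolds for quasilinear equations are given in \cite{SZ,UM}; we do not use them. In this section the constants may depend on the V-state and on $N$.

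\begin{proposition}\label{nonlin}
Let $0<s\le\delta_0/m$. If $h_*=h_{m,s}$ has a growing mode, then it is nonlinearly unstable.
\end{proposition}

\begin{proof}
\emph{Step 1: an approximate solution.} By conservation, the form $\langle L\cdot,\cdot\rangle$ vanishes on the span of the growing modes. It is positive on the functions with no frequency $|k|<2m$, which form a space of finite codimension. So the span is finite-dimensional, and we can choose a growing mode $e^{\mu t}u$ with $\beta=\operatorname{Re}\mu$ maximal. We may assume that $u\in X_q$ for some $q$ and that $\operatorname{Re}u\neq0$. By Proposition \ref{stable}, $q$ is not a multiple of $m$.

For an integer $\ell\ge2$, consider
$$
a^\sharp=h_*+\sum_{1\le i+j\le\ell}e^{(i\mu+j\bar\mu)t}u^{ij},\qquad u^{10}=u,\quad u^{01}=\bar u,
$$
where $i,j\ge0$ are integers. We insert this sum in $\partial_ta^\sharp+\partial_x(\nabla H(a^\sharp)-\Omega_{m,s}a^\sharp)=0$ and expand. For $i+j\ge2$ we get
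$$
(i\mu+j\bar\mu+\partial_xL)u^{ij}=f^{ij},
$$
where $f^{ij}$ is smooth and depends only on the terms of lower degree. The real part of $i\mu+j\bar\mu$ exceeds $\beta$. By Lemma \ref{ell}-(2) there is a unique smooth solution, and $u^{ji}=\overline{u^{ij}}$. Hence $a^\sharp$ is real. By Proposition \ref{sob}, its residual and the time derivative of the residual are $O(e^{(\ell+1)\beta t})$ in every $X^n$ as $t\to-\infty$.

We now pass to the frame rotating at angular velocity $-1$, where \eqref{CD} becomes
$$
\partial_th+\partial_x\big(\nabla H(h)+h\big)=0.
$$
In this frame the approximate solution is $a(t,x)=a^\sharp(t,x-(\Omega_{m,s}+1)t)$.

\emph{Step 2: the energy estimate.} Fix $N\ge3$. On the range of $\Pi_K$, define
$$
B(h)=\Pi_K\partial_x\big(\nabla^2H(h)+1\big).
$$
Let $\mathcal U$ be the set of functions within a small distance $r_0$, in $X^N$, of a translate of $h_*$. By Lemma \ref{ell}-(1) and Proposition \ref{sob}, $B(h):X^{j+1}\to X^j$ is an isomorphism for $h\in\mathcal U$ and $0\le j\le N-1$, uniformly in $h$ and $K$. By \eqref{hess} with $m=1$, the form $\nabla^2H(h)+1$ is coercive on $X$.

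Let $T<t_0$, where $t_0$ is very negative, depending on $\ell$. Put $a_K=\Pi_Ka$ and
$$
r=\partial_ta_K+\Pi_K\partial_x\big(\nabla H(a_K)+a_K\big).
$$
For $K$ large, depending on $T$, the following hold on $[T,t_0]$: the function $a_K$ is within $r_0/2$ of a translate of $h_*$, the norm $\|\partial_ta_K\|_N$ is bounded independently of $\ell$, and
$$
\|r\|_{N-1}+\|\partial_tr\|_{N-1}\le C_\ell\,e^{(\ell+1)\beta t}.
$$
Let $h$ solve the ordinary differential equation
$$
\partial_th+\Pi_K\partial_x\big(\nabla H(h)+h\big)=0,\qquad h(T)=a_K(T),
$$
and set $d=h-a_K$. We work on the interval where $\|d\|_N\le r_0/2$. There $\|\partial_th\|_{N-1}\lesssim1$. The implicit constants below do not depend on $\ell$, $T$ or $K$.

First, $\partial_td=-\tilde Bd-r$, with $\tilde B=\int_0^1B(a_K+\xi d)\,d\xi$. This operator is also a small perturbation of $B$ at a translate of $h_*$, so it is an isomorphism. Hence
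\begin{equation}\label{dN}
\|d\|_N\lesssim\|\partial_td\|_{N-1}+\|r\|_{N-1}.
\end{equation}
Next, writing $B=B(h)$ and differentiating the two equations in time, we get
$$
\partial_t^2d=-B\,\partial_td-\big(B-B(a_K)\big)\partial_ta_K-\partial_tr.
$$
The function $v=B^{N-1}\partial_td$ satisfies $\|v\|_0\approx\|\partial_td\|_{N-1}$ and $\partial_tv=-Bv+f$, where
$$
f=\sum_{j=0}^{N-2}B^j(\partial_tB)B^{N-2-j}\partial_td-B^{N-1}\Big(\big(B-B(a_K)\big)\partial_ta_K+\partial_tr\Big).
$$
Here $\partial_tB=\Pi_K\partial_x\nabla^3H(h)(\partial_th,\cdot)$. By Proposition \ref{sob}, it is bounded from $X^{j+1}$ to $X^j$ for $j\le N-2$. The same proposition gives $\|(B-B(a_K))\partial_ta_K\|_{N-1}\lesssim\|d\|_N$. With \eqref{dN}, we obtain
$$
\|f\|_0\lesssim\|v\|_0+C_\ell\,e^{(\ell+1)\beta t}.
$$
Let $\mathcal E=\langle(\nabla^2H(h)+1)v,v\rangle\approx\|v\|_0^2$. The term $-Bv$ does not contribute to its derivative, because $\Pi_K\partial_x$ is skew-symmetric. Therefore
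$$
\frac{d\mathcal E}{dt}=\big\langle\nabla^3H(h)(\partial_th,v),v\big\rangle+2\big\langle(\nabla^2H(h)+1)v,f\big\rangle\le C_*\mathcal E+C_\ell\,e^{2(\ell+1)\beta t},
$$
with $C_*$ independent of $\ell$.

We fix $\ell$ so that $2(\ell+1)\beta>C_*$. At time $T$ we have $\partial_td=-r$. Gronwall's lemma and \eqref{dN} then give
\begin{equation}\label{close}
\|d(t)\|_N\le C_\ell\,e^{(\ell+1)\beta t},
\end{equation}
uniformly in $T$ and $K$. If $t_0$ is negative enough, the right side is less than $r_0/2$. So \eqref{close} holds on all of $[T,t_0]$.

\emph{Step 3: conclusion.} We let $K\to\infty$ and then $T\to-\infty$. By Ascoli's theorem, a subsequence converges in $X^{N-1}$, locally uniformly in time. Proposition \ref{sob} allows us to pass to the limit in the equation. Returning to the original frame, we obtain a solution $\tilde h$ of \eqref{CD} on $]-\infty,t_0]$ with
$$
\tilde h(t,x+\Omega_{m,s}t)=h_*(x)+2\operatorname{Re}\big(e^{\mu t}u(x)\big)+O(e^{2\beta t})\qquad\text{in }X^N.
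$$
The frequencies of $u$ are not multiples of $m$. Hence there is a time $t_1\le t_0$ at which $\tilde h(t_1)$ is not $\frac{2\pi}m$-periodic.

The center of mass is conserved and tends to the origin as $t\to-\infty$, so it is the origin. A rigid copy of $D_{h_*}$ centered at the origin is $m$-fold symmetric about it. Thus $D_{\tilde h(t_1)}$ is not a rigid copy of $D_{h_*}$, and by compactness it is at positive $L^1$ distance from all of them. A time translation and a rotation complete the proof.
\end{proof}

\section{$m$-fold symmetry}
We now show that every V-state near the disc is symmetric and belongs to one of the branches. Nothing is assumed about $\Omega$. In particular, for $\alpha<1$ it could be close to $\lim_k\Omega_k$, where the linearized operator at the disc is not Fredholm.

\begin{proposition}\label{class}
Assertion $(2)$ of Theorem \ref{T2} holds.
\end{proposition}

\begin{proof}
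Let $(h,\Omega)$ be a V-state with $0<\delta\triangleq\|h\|_{C^p}\le\delta_1$. Suppose that $\|h\|_{L^\infty}\lesssim\delta n^{-p}$ for some integer $n\ge1$. By interpolation, $|h|_n\lesssim\delta n^{1-p}$. For the weight $w$ attached to $n$, the choice of $p$ in \eqref{kappa} ensures that $\rho n^{1-p}+n^{2-2p}\lesssim1/n$. Then \eqref{hess} gives
\begin{equation}\label{small}
\|\nabla^2H(f)-\Lambda\|_w\lesssim\delta/n
\end{equation}
for every convex combination $f$ of $0$ and of translates and reflections of $h$.

\emph{Step 1: an upper bound for $\Omega$.} Choose $n\ge1$ with
$$
\delta(2n)^{-p}<\|h\|_{L^\infty}\le\delta n^{-p}.
$$
We claim that $\Omega<\Omega_{2Kn}$ for a large integer $K$ depending only on $\alpha$. Assume the contrary. Then $\Omega-\Omega_k\ge c_Kw_k$ for $|k|\le Kn$, with $c_K>0$. We write \eqref{V} as
$$
(\Omega-\Lambda)h=\int_0^1\big(\nabla^2H(\xi h)-\Lambda\big)h\,d\xi
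$$
and test it against $\Pi_{Kn}h$. For small $\delta$, \eqref{small} yields
$$
\|\Pi_{Kn}h\|_w\le C_K\frac\delta n\,\|h-\Pi_{Kn}h\|_w.
$$
By \eqref{w3} and the $C^p$ bound,
$$
\|h-\Pi_{Kn}h\|_w^2\lesssim n^{\alpha-2}\sum_{|k|>n}|k||h_k|^2\lesssim\delta^2n^{\alpha-1-2p}.
$$
Since $w_k\ge n^{\alpha-1}$, the Cauchy--Schwarz inequality gives $\sum_{|k|\le Kn}|h_k|\le C_K\delta^2n^{-p}$. On the other hand, a smooth Fourier cutoff supported in $|k|\le Kn$ approximates $h$ uniformly to within $C\delta(Kn)^{-p}$. Thus
$$
\|h\|_{L^\infty}\le\big(CK^{-p}+C_K\delta\big)\,\delta n^{-p}.
$$
Taking $K$ large and then $\delta_1$ small, we contradict the choice of $n$.

\emph{Step 2: symmetry.} Let $m\ge1$ minimize $|\Omega-\Omega_m|$. By Step 1 such an $m$ exists and $m\le2Kn$. Hence $\|h\|_{L^\infty}\lesssim\delta m^{-p}$, and \eqref{small} holds with $m$ in place of $n$. From now on $w$ is attached to $m$. By minimality and \eqref{w2},
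$$
|\Omega_k-\Omega|\ge\tfrac12|\Omega_k-\Omega_m|\gtrsim w_k/m\qquad\text{for }|k|\ne m.
$$
Let $\hat h$ be $0$, a translate of $h$, or a reflection of $h$. It solves \eqref{V} with the same $\Omega$. So $d=h-\hat h$ satisfies $(\Lambda-\Omega+\bar R)d=0$ for some $\bar R$ with $\|\bar R\|_w\lesssim\delta/m$. Testing against
$$
v=\sum_{|k|\ne m}\operatorname{sign}(\Omega_k-\Omega)\,d_ke_k,
$$
we find $\|v\|_w\lesssim\delta\|d\|_w$. As $d$ is real, this implies
\begin{equation}\label{one}
\|d\|_{L^2}\lesssim|d_m|.
\end{equation}

If $m=1$, the condition $\int(1+2h)^{3/2}e^{ix}dx=0$ on the center of mass gives $|h_1|\lesssim\delta\|h\|_{L^2}$. Then \eqref{one} with $\hat h=0$ forces $h=0$. Therefore $m\ge2$, and $h_m\ne0$ by \eqref{one}.

After a rotation, $s\triangleq2h_m$ is positive. It satisfies $s\lesssim\delta m^{-p}$, so $s\le\delta_0/m$ for small $\delta_1$. The functions $h(x+\frac{2\pi}m)$ and $h(-x)$ have the same $m$-th coefficient as $h$. By \eqref{one}, they are both equal to $h$.

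\emph{Step 3: identification.} Now let $d=h-h_{m,s}$. Its frequencies satisfy $|k|\ge2m$, and
$$
(\Lambda-\Omega+\bar R)d=(\Omega-\Omega_{m,s})\,h_{m,s}
$$
for some $\bar R$ with $\|\bar R\|_w\lesssim\delta$. For $|k|\ge2m$ we have $\Omega_k-\Omega\ge\frac12(\Omega_k-\Omega_m)\gtrsim w_k$. Testing against $d$, and then against $\cos mx$, gives
$$
\|d\|_w\lesssim m^{\frac{1-\alpha}2}\,s\,|\Omega-\Omega_{m,s}|\lesssim\delta\|d\|_w.
$$
Hence $d=0$ and $\Omega=\Omega_{m,s}$.
\end{proof}

This completes the proof of Theorem \ref{T2}.

\begin{proof}[Proof of Theorem \ref{T1}]
By Theorem \ref{T2}-(2), after a rotation $D$ is given by $h=h_{m,s}$ with $0<s\lesssim\delta m^{-p}$. In particular $\eps\lesssim\delta$. The formula for the curvature in polar coordinates gives $\mathcal K=1-h''(1+O(\eps))+O(\eps)$. Moreover $\|g''\|_{L^\infty}\lesssim m\tn g\lesssim\eps\,m^2s$. Thus
$$
\|\mathcal K-1\|_{L^\infty}=m^2s\,(1+O(\delta))+O(\delta).
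$$
Choose $m_1$ such that $|m^2s_m-\kappa|<\eta/2$ for $m\ge m_1$. For these $m$ and small $\delta$, the hypothesis of (2) implies $s<s_m$, and that of (3) implies $s>s_m$. For $m<m_1$ we have $m^2s\lesssim\delta m_1^{2-p}$. So, for small $\delta$, $s<s_m$ and the hypothesis of (3) cannot hold. We conclude by Theorem \ref{T2}.
\end{proof}

\section{Limiting case $\alpha=0$ and open questions}\label{last}
Our results do not cover the Euler equations. Although $\kappa_\alpha\to0$ as $\alpha\to0$, this says nothing about Burbea's V-states, because our estimates are not uniform in that limit. The cubic part of the energy contributes to \eqref{S} a relative error $O(\rho^2)$, with $\rho\approx m^{-\alpha}$. At $\alpha=0$ there is no such gain, and this contribution has to be computed together with the quartic one.

For $\alpha>0$, three questions are left open. The first is nonlinear stability for $s<s_m$. The conserved forms $L-\nu J$ used above depend on the class $q$, so they do not come from a single invariant of the nonlinear flow. The second is the behavior at $s=s_m$ and beyond the amplitude $\delta_0/m$. The third is whether the classification holds in a $C^1$ neighborhood of the disc.

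\begin{thebibliography}{99}
\bibitem{BF} T. B. Benjamin and J. E. Feir, \emph{The disintegration of wave trains on deep water}, J. Fluid Mech. 27 (1967).
\bibitem{BCGS} M. Berti, S. Cuccagna, F. Gancedo and S. Scrobogna, \emph{Paralinearization and extended lifespan for solutions of the $\alpha$-SQG sharp front equation}, Adv. Math. 460 (2025).
\bibitem{BMV} M. Berti, A. Maspero and P. Ventura, \emph{Full description of Benjamin--Feir instability of Stokes waves in deep water}, Invent. Math. 230 (2022).
\bibitem{BM} T. Bridges and A. Mielke, \emph{A proof of the Benjamin--Feir instability}, Arch. Ration. Mech. Anal. 133 (1995).
\bibitem{B} J. Burbea, \emph{Motions of vortex patches}, Lett. Math. Phys. 6 (1982).
\bibitem{BL} J. Burbea and M. Landau, \emph{The Kelvin waves in vortex dynamics and their stability}, J. Comput. Phys. 45 (1982).
\bibitem{CCG} A. Castro, D. C\'ordoba and J. G\'omez-Serrano, \emph{Existence and regularity of rotating global solutions for the generalized surface quasi-geostrophic equations}, Duke Math. J. 165 (2016).
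\bibitem{CCG2} A. Castro, D. C\'ordoba and J. G\'omez-Serrano, \emph{Uniformly rotating analytic global patch solutions for active scalars}, Ann. PDE 2 (2016).
\bibitem{CCZ} A. Castro, D. C\'ordoba and F. Zheng, \emph{Stability of traveling waves for the Burgers--Hilbert equation}, Anal. PDE 16 (2023).
\bibitem{CGP} A. Castro, J. G\'omez-Serrano and M. M. G. Pascual-Caballo, \emph{Linear instability of a Burgers--Hilbert traveling wave}, arXiv:2605.03920.
\bibitem{CCCGW} D. Chae, P. Constantin, D. C\'ordoba, F. Gancedo and J. Wu, \emph{Generalized surface quasi-geostrophic equations with singular velocities}, Comm. Pure Appl. Math. 65 (2012).
\bibitem{CJ} K. Choi and I.-J. Jeong, \emph{Stability and instability of Kelvin waves}, Calc. Var. Partial Differential Equations 61 (2022).
\bibitem{DZ} G. S. Deem and N. J. Zabusky, \emph{Vortex waves: stationary ``V states'', interactions, recurrence, and breaking}, Phys. Rev. Lett. 40 (1978).
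\bibitem{G} F. Gancedo, \emph{Existence for the $\alpha$-patch model and the QG sharp front in Sobolev spaces}, Adv. Math. 217 (2008).
\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi and Y. Yao, \emph{Symmetry in stationary and uniformly rotating solutions of active scalar equations}, Duke Math. J. 170 (2021).
\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GHS} Y. Guo, C. Hallstrom and D. Spirn, \emph{Dynamics near an unstable Kirchhoff ellipse}, Comm. Math. Phys. 245 (2004).
\bibitem{HH} Z. Hassainia and T. Hmidi, \emph{On the V-states for the generalized quasi-geostrophic equations}, Comm. Math. Phys. 337 (2015).
\bibitem{HHM} Z. Hassainia, T. Hmidi and N. Masmoudi, \emph{KAM theory for active scalar equations}, arXiv:2110.08615.
\bibitem{HMW} Z. Hassainia, N. Masmoudi and M. H. Wheeler, \emph{Global bifurcation of rotating vortex patches}, Comm. Pure Appl. Math. 73 (2020).
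\bibitem{H} T. Hmidi, \emph{Rotating vortex patches: rigidity, bifurcation, and unified structures}, arXiv:2609.07895.
\bibitem{HTZ} D. Huang, J. Tong and X. Zheng, \emph{Uniformly rotating vortex patches with 90-degree corners}, arXiv:2608.13134.
\bibitem{HS} J. K. Hunter and J. Shu, \emph{Regularized and approximate equations for sharp fronts in the surface quasi-geostrophic equation and its generalizations}, Nonlinearity 31 (2018).
\bibitem{LZ} Z. Lin and C. Zeng, \emph{Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. 275 (2022).
\bibitem{L} A. E. H. Love, \emph{On the stability of certain vortex motions}, Proc. London Math. Soc. 25 (1893).
\bibitem{NS} H. Q. Nguyen and W. A. Strauss, \emph{Proof of modulational instability of Stokes waves in deep water}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{P} J. Park, \emph{Quantitative estimates for uniformly-rotating vortex patches}, Adv. Math. 411 (2022).
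\bibitem{R} J. L. Rodrigo, \emph{On the evolution of sharp fronts for the quasi-geostrophic equation}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{SZ} J. Shatah and C. Zeng, \emph{Invariant manifolds for capillary waves and a class of quasilinear PDEs}, arXiv:2602.17844.
\bibitem{T} Y. Tang, \emph{Nonlinear stability of vortex patches}, Trans. Amer. Math. Soc. 304 (1987).
\bibitem{UM} \emph{Unstable manifolds for quasi-linear PDEs with applications to water waves}, preprint, arXiv:2612.50974.
\bibitem{W} Y. H. Wan, \emph{The stability of rotating vortex patches}, Comm. Math. Phys. 107 (1986).
\end{thebibliography}
\end{document}
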